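\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\HH}{\mathbb H}
\newcommand{\mc}{\mathcal}
\newcommand{\X}{\overline X}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Exact virtual homological torsion]{Exact virtual homological torsion of closed hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed hyperbolic $3$--manifold. We show that every finite abelian group $A$ is isomorphic to the entire torsion subgroup of $H_1(M';\Z)$ for some finite cover $M'\to M$. In particular, $M$ has a finite cover with torsion-free homology. The degree can be taken logarithmic in $|A|$, which is optimal. For closed hyperbolic manifolds this sharpens theorems of Sun and of Chu--Groves, in which $A$ is a direct factor.
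\end{abstract}

\maketitle

\section{Introduction}

Sun \cite{Sun} proved that every finite abelian group $A$ is a direct factor of the first homology of some finite cover of any given closed hyperbolic $3$--manifold. Chu and Groves \cite[Theorem 1.1]{CG} extended this to all irreducible $3$--manifolds with empty or toroidal boundary other than graph manifolds. Both proofs find $A$ in the homology of an immersed $2$--complex, and then pass to a cover whose fundamental group retracts onto that of the complex. This gives no control over the rest of the torsion.

In this paper we show that for closed hyperbolic manifolds the rest of the torsion can be removed. Write $T(N)$ for the torsion subgroup of $H_1(N;\Z)$.

\begin{theorem}\label{t:main}
Let $M$ be a closed hyperbolic $3$--manifold. There is a constant $C$ so that for every finite abelian group $A$ there is a connected cover $M'\to M$ of degree at most $C\log(2|A|)$ with
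\[ T(M')\cong A. \]
\end{theorem}

The degree bound is optimal up to the value of $C$. Indeed, the first homology of a cover of degree $d$ has a presentation with $O(d)$ relations of bounded length, so its torsion has order $e^{O(d)}$ by Hadamard's inequality.

As far as we know, Theorem \ref{t:main} is new even for $A=0$. Friedl and Herrmann \cite{FH} and Liu \cite{Liu} produce covers with large or nontrivial torsion. Ascari and Fruchter \cite{AF} prescribe the torsion exactly in covers of certain $2$--complexes made of surfaces. Brock and Dunfield \cite{BD} construct homology spheres which Benjamini--Schramm converge to $\HH^3$, but not as covers of a fixed manifold. Guo \cite{Guo} constructs cofinal towers with torsion-free homology over the cusped manifolds associated to ideal right-angled polyhedra. Theorem \ref{t:main} gives such towers over every closed hyperbolic $3$--manifold.

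\begin{corollary}
Let $M$ be a closed hyperbolic $3$--manifold and let $A_1,A_2,\ldots$ be finite abelian groups. There is a tower of finite covers $M\leftarrow M_1\leftarrow M_2\leftarrow\cdots$ with $T(M_i)\cong A_i$ so that every connected finite cover of $M$ is covered by some $M_i$.
\end{corollary}

To see this, enumerate the finite covers of $M$ and apply Theorem \ref{t:main} to a common cover of $M_{i-1}$ and the $i$th one.

Our basic operation is to cut a cover along two copies of the same immersed surface and reglue crosswise. In Section \ref{s:blocks} we build Kleinian manifolds with prescribed homological relations. In Section \ref{s:cyclic} we embed many copies of such a manifold in a cyclic cover whose torsion is carried by a single cross-section. In Section \ref{s:gates} we show that regluing among suitable pieces, called gates, can carry out integer linear computations, and so remove or create torsion. There is a circularity here: to remove the torsion carried by a surface we need a gate containing that surface, and the cover containing this gate has torsion of its own. Section \ref{s:types} breaks the circle, by showing that the new torsion can always be handled with a list of surfaces fixed in advance. We prove Theorem \ref{t:main} in Section \ref{s:proof}.

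The use of immersed surfaces to imitate the cells of a complex goes back to Sun \cite{Sun,SunDom}, and surfaces are used to encode linear equations in \cite{AF}. We use that $M$ is closed and hyperbolic in several places. Whether the conclusion of Theorem \ref{t:main} holds for the cusped and mixed manifolds treated in \cite{CG} is left open.

\section{Blocks}\label{s:blocks}

Let $M=\HH^3/\Gamma$ be closed. By Agol \cite{Agol}, every finitely generated subgroup of $\Gamma$ is separable, and after passing to a finite cover we may assume that $M$ is oriented and fibers over the circle. Let $\psi\colon\Gamma\to\Z$ be the fibered class. By Kahn and Markovic \cite{KM} (see \cite[Theorem 1.1]{CF}), any two disjoint closed round discs in $S^2$ are separated by the limit set of a closed quasi-Fuchsian surface subgroup of $\Gamma$.

Covers may be disconnected, homology is integral unless stated otherwise, and embeddings between manifolds immersed in $M$ commute with the immersions.

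For a convex cocompact subgroup $J<\Gamma$ of infinite index, with limit set $\Lambda(J)$ and domain of discontinuity $\Omega(J)$, put $X_J=\HH^3/J$ and $\X_J=(\HH^3\cup\Omega(J))/J$. A \emph{Kleinian manifold} is a finite disjoint union of such $\X_J$.

\begin{definition}
A \emph{block} is a compact submanifold of the interior of a Kleinian manifold whose complement is a collar of the conformal boundary. A block $Z$ is \emph{clean} if $\partial Z$ is connected and $H_1(Z)$ is torsion-free.
\end{definition}

By separability, every block embeds in a finite cover of $M$. We build blocks by cutting and pasting. Suppose compact pieces of Kleinian manifolds are glued by elements of $\Gamma$ to form a compact connected manifold with nonempty boundary, locally modeled on $\HH^3\cup S^2$. Its interior is complete and so covers $M$. Hence it is again a Kleinian manifold.

For example, given two round discs in $S^2$, some $g\in\Gamma$ maps the exterior of the first into the second. Remove the half-spaces over the first disc and over the image of its exterior, and glue by $g$. Using small discs, we see that we can attach a $1$--handle to a block between any two boundary components, possibly equal, and obtain a block.

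\subsection{Attaching surfaces}

A \emph{label} is a pair $(c,\mc A)$, where $1\ne c\in\Gamma$ and $\mc A$ is a smooth closed annulus in the torus $\partial\X_{\langle c\rangle}$ whose core represents $c$. Let $\widetilde{\mc A}$ be its preimage in $S^2$ and let $c^\pm$ be the fixed points of $c$. Suppose that, after conjugating $J$, we have $c\in J$ and $\widetilde{\mc A}\subset\Omega(J)$, and that $\mc A\to\partial\X_J$ is injective. Then we call the image a \emph{copy} of $\mc A$. A simple closed curve in $\partial\X_J$ which is nontrivial in $J$ has such a neighborhood.

\begin{lemma}\label{l:necklace}
For every label $(c,\mc A)$ there is a closed quasi-Fuchsian surface subgroup of $\Gamma$ which contains $c$ and has limit set in $\operatorname{int}\widetilde{\mc A}\cup\{c^\pm\}$.
\end{lemma}

\begin{proof}
Run a closed chain of an even number of small round discs along the core of $\mc A$, so that consecutive circles cross and all other pairs of discs are disjoint. Lift each circle to $S^2$ and approximate it by the limit set of a quasi-Fuchsian group $S_i$. Then $\Xi=\bigcup_{n,i}c^n\Lambda(S_i)$ is connected. Pass to finite-index subgroups so that the half-space over the exterior of a slightly larger disc embeds in $\X_{S_i}$. By cutting and pasting, $c$ and the $S_i$ with $i$ odd generate a convex cocompact group $J_1$ with limit set in $\operatorname{int}\widetilde{\mc A}\cup\{c^\pm\}$. The even indices give such a group $J_2$.

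We combine these as in \cite{Gitik,BC}. Fix $o\in\HH^3$ and let $J_0=J_1\cap J_2$, which is finitely generated. Choose finite-index subgroups $J_0\le J_i'\le J_i$ so that all elements of $J_i'\setminus J_0$ move $o$ by at least $R$. Let $H=\langle J_1',J_2'\rangle$. Write an element of $H\setminus J_0$ as an alternating product $g_1\cdots g_n$ of elements of the sets $J_i'\setminus J_0$, minimizing $\sum d(o,g_io)$.

Bounded neighborhoods of $J_1o$ and $J_2o$ meet in a bounded neighborhood of $J_0o$. So the Gromov products $(g_i^{-1}o,g_{i+1}o)_o$ are bounded independently of $R$, since otherwise moving an element of $J_0$ from $g_i$ to $g_{i+1}$ would reduce the sum. For large $R$ the corresponding broken geodesics are therefore uniform quasi-geodesics. It follows that $H$ is convex cocompact and that $\Lambda(H)$ lies within $O(e^{-R})$ of $\Lambda(J_1)\cup\Lambda(J_2)$. The complement of $\operatorname{int}\widetilde{\mc A}\cup\{c^\pm\}$ is compact modulo $\langle c\rangle$, so it misses $\Lambda(H)$ for large $R$.

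The component of $\Lambda(H)$ containing $\Xi$ is the limit set of its stabilizer $H_0$, which is a one-ended free factor of $H$ containing $c$. Thus $\X_{H_0}$ has incompressible boundary. The component of $\Omega(H_0)$ containing the above complement is $c$--invariant, and its stabilizer is the required group.
\end{proof}

\begin{lemma}\label{l:attach}
Let $r\in\{1,2\}$, and let $\X$ be a Kleinian manifold whose boundary contains $r$ disjoint copies of $\mc A$. There is a Kleinian manifold of the form $\X\cup(D\times[0,1])$ as follows. The closed surface $D$ is a cyclic chain of $r$ copies of a connected surface $F$ with two boundary curves, and $\psi|_F\neq0$. Neighborhoods of the $r$ joining curves in $D\times\{1\}$ are glued to the copies of $\mc A$. The rest of $\partial\X$ is unchanged.

Any given compact subset of the interior of $\X$ can be kept embedded. If that subset lies in the convex core, the piece glued in depends only on $(c,\mc A)$ and $r$.
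\end{lemma}

\begin{proof}
Let $U\subset\X_{\langle c\rangle}$ be a thin solid torus meeting the boundary in $\mc A$. Choose it so that its points off the boundary lie in open half-spaces over round discs in $\widetilde{\mc A}$. Disjoint discs span disjoint half-spaces, so there are $r$ disjoint embedded copies of $U$ in $\X$, missing the convex core. If $U$ is thin enough they also miss a given compact set.

Let $V$ be the closure of $\X_{\langle c\rangle}\setminus U$, and let $S$ be the group from Lemma \ref{l:necklace}. Since $\langle c\rangle$ is separable, we may replace $S$ by a finite-index subgroup containing $c$ so that $V$ embeds in $\X_S$. This manifold is a surface times an interval, and $V$ is a collar of an annulus in one boundary component. In particular $c$ is simple on the surface.

Pass to a double cover in which $c$ has two lifts that are not homologous, and keep one lift. It is non-separating. The class $\psi$ is nonzero on the surface and invariant under the deck group, so it is not a multiple of the dual of this lift. Hence $\psi$ is nonzero on the complement $F$. Finally, take the $r$--fold cyclic cover dual to the lift. Remove the $r$ copies of $V$ from it, remove the $r$ copies of $U$ from $\X$, and glue.
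\end{proof}

\subsection{Doubling and closing}\label{ss:double}

Let $Z$ be a block with connected boundary, and let $c_1,\ldots,c_s\subset\partial Z$ be disjoint simple closed curves, nontrivial in $\pi_1Z$. To \emph{double along the $c_i$}, take a second copy $Z'$ of $Z$, with the same orientation, and apply Lemma \ref{l:attach} with $r=2$ to each pair $c_i,c_i'$. Then add $1$--handles to make the boundary connected. The resulting block $Z^+$ satisfies
\begin{equation}\label{e:double}
H_1(Z^+)\cong \frac{H_1(Z)\oplus H_1(Z')}{\langle c_i-c_i'\rangle}\oplus(\text{a free abelian group}).
\end{equation}
The curves $c_i$ and $c_i'$ cobound a surface $F$ outside the interiors of $Z$ and $Z'$.

Now let $\alpha\in H^1(Z)$ be dual to a properly embedded surface $G$. If $[\partial G]=0$ in $H_1(\partial Z)$, then $\alpha$ is dual to a class in $H_2(Z)$. Otherwise $[\partial G]=m[c]$ for a simple closed curve $c$. We may assume that $c$ is nontrivial in $\pi_1Z$: add two $1$--handles and band-sum $c$ with a separating curve representing their commutator. Double along $c$. Then $G-G'\pm mF$ is a $2$--cycle in $Z^+$. Its dual class restricts to $\alpha$ on $Z$, to $-\alpha$ on $Z'$, and to $0$ on $D$. We call this \emph{closing} $\alpha$.

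If $Z$ is clean then $c=0$ in $H_1(Z)$. By \eqref{e:double}, $Z^+$ is then clean and $H_1(Z)\to H_1(Z^+)$ is split injective. Closing the elements of a basis in turn gives the following.

\begin{lemma}\label{l:close}
A clean block $Z$ embeds in a clean block $Z^+$ so that every class in $H^1(Z)$ is given by intersection with a class in $H_2(Z^+)$.
\end{lemma}

\section{Cyclic covers}\label{s:cyclic}

A \emph{wall} in a cover of $M$ is a closed, connected, embedded, co-oriented quasi-Fuchsian surface. For a block $Z$, let $Z^\circ$ be obtained by cutting along a maximal system of compressing discs and discarding balls. This section is devoted to the following result.

\begin{proposition}\label{p:cyclic}
Let $Z$ be a connected block which is not a handlebody. There are a connected finite cover $N\supset Z$, a primitive class $\theta\in H^1(N)$ vanishing on $Z$, and a disjoint union of walls $\Sigma\subset N\setminus Z^\circ$ dual to $\theta$, so that:
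\begin{enumerate}
\item $H_1(N\setminus(Z^\circ\cup\Sigma))$ is torsion-free.
\item If $H_1(Z)$ is torsion-free then so is $H_1(W_L)$ for all $L\ge1$. Here $W_L$ is the $L$--fold cyclic cover of $N$ dual to $\theta$, cut along one lift of $\Sigma$.
\end{enumerate}
\end{proposition}

\subsection{Linking numbers along the flow}

The pseudo-Anosov suspension flow identifies $\HH^3$ with $\mc O\times\R$, where $\mc O$ is the universal cover of the fiber. Call the second coordinate \emph{height}, so that $g\in\Gamma$ raises height by $\psi(g)$. The flow lines are vertical, and they are uniform quasi-geodesics because height is coarsely Lipschitz. By stable and unstable leaves we mean the $2$--dimensional, flow-invariant ones.

Fix a field $k$ and let $\K=k((t))$, with the $t$--adic topology. A \emph{$\pm$--chain} on $X_J$ is a finite $\K$--combination of simplices in $\HH^3$, modulo $je=t^{\pm\psi(j)}e$ for $j\in J$. Write $H^\pm_*$ for the resulting homology, and $H_*^\theta$ for homology twisted in the same way by another class $\theta$. All chains are taken in general position.

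For paths $e,e'$ in $\HH^3$, let $\langle e,e'\rangle$ be the signed number of flow segments running up from $e$ to $e'$. For a $+$--cycle $u$ and a disjoint $-$--cycle $v$, both of dimension one, put
\[ \lk_J(u,v)=\sum_{g\in J}t^{\psi(g)}\langle u,gv\rangle\in\K. \]
Only finitely many $g\in\Gamma$ with $\psi(g)$ below a given bound have $\langle u,gv\rangle\ne0$, so the sum converges. It is the intersection number of $v$ with the $t$--adically convergent chain $u\times[0,\infty)$. Hence it has the usual properties of a linking number. It vanishes if either cycle bounds in the complement of the other. If both cycles lie on a closed surface, the two push-offs of $v$ give values differing by $\pm u\cdot v$.

The same definition applies to subgroups of finite index. Write $J_n\to J$ if $J\le J_n$ and each element outside $J$ lies in only finitely many $J_n$. In that case $\lk_{J_n}(u,v)\to\lk_J(u,v)$, and any compact subset of $X_J$ embeds in $X_{J_n}$ for large $n$.

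Fix $\gamma\in\Gamma$ with $\psi(\gamma)>0$ which preserves a nonsingular flow line and the co-orientations of its stable and unstable leaves $W^s,W^u$. Let $\gamma^+$ and $\gamma^-$ be its attracting and repelling fixed points. Let $J$ be convex cocompact of infinite index. When $g\gamma^+\notin\Lambda(J)$, respectively $g\gamma^-\notin\Lambda(J)$, put
\[ \alpha_g(u)=\sum_{j\in J}t^{-\psi(j)}(ju\cdot gW^s),\qquad
\beta_g(v)=\sum_{j\in J}t^{\psi(j)}(jv\cdot gW^u). \]
A flow ray from $Ju$ to $g\gamma^+$ passes through a fixed compact set. So $\psi(j)\to-\infty$ along the nonzero terms of the first sum, and it converges. The second sum is symmetric.

\begin{lemma}\label{l:detect}
If $u\neq0$ in $H_1^+(X_J)$ then some $\alpha_g(u)$ is nonzero. If $v\ne0$ in $H_1^-(X_J)$ then some $\beta_g(v)$ is nonzero.
\end{lemma}

\begin{proof}
By reversing the flow, it suffices to treat $u$. Suppose that every $\alpha_g(u)$ vanishes.

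Choose a $\pi_1$--surjective finite graph in $M$, missing the singular orbits, made of trees joined by arcs as follows. Each tree lies in an unstable leaf. Each arc is horizontal and lies in the image of $W^s$, which is dense. Give each tree a second position by sliding it a small distance in the horizontal stable direction, lengthening or shortening the adjacent arcs. Let $r$ be large compared to the diameters of the lifts of all these pieces.

Call a forward flow ray starting on $Ju$ a \emph{$u$--ray}. Let $p\in\HH^3$ be at a large distance $R$ from the convex hull of $Ju$. Consider the $u$--rays which meet the ball $B(p,r)$, or lie in the same stable leaf as one which does. They are uniform quasi-geodesics. So their endpoints lie outside $\Lambda(J)$, and they all pass boundedly close to the point of the hull nearest to $p$. If there are any such rays, that point is lower than $p$ by an amount tending to infinity with $R$. Consequently:
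\begin{itemize}
\item[$(*)$] These rays all start below $B(p,r)$. Measured at the height of $p$, their unstable leaves lie within transverse distance $\epsilon(R)$ of each other, where $\epsilon(R)\to0$.
\end{itemize}

Let $z$ be a $-$--cycle in $X_J$ far from the hull. Move it a bounded distance into the preimage of the graph. By $(*)$, each tree in $z$ has a position whose transverse distance from all nearby $u$--rays is bounded below, independently of $R$. Use that position. Now $u$--rays meet $z$ only in its arcs.

Suppose a $u$--ray meets a lifted arc $s\subset gW^s$. Then $g\gamma^+\notin\Lambda(J)$, and the ray crosses $s$ at a definite distance from its ends. By $(*)$, every $u$--ray in $gW^s$ crosses $s$. The contribution of $s$ to $\lk_J(u,z)$ is therefore a multiple of $\alpha_g(u)=0$. Thus $\lk_J(u,z)=0$.

Let $Y$ be the boundary of a large block in $X_J$. The chain $u\times[0,\infty)$ meets $Y$ in a class $u'\in H_1^+(Y)$ homologous to $u$. We have shown that $u'\cdot z=0$ for all $z\in H_1^-(Y)$. By Poincar\'e duality $u'=0$, so $u=0$.
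\end{proof}

\begin{lemma}\label{l:perturb}
Suppose $g_1\gamma^+,g_2\gamma^-\notin\Lambda(J)$, and let $h_n=g_1\gamma^ng_2^{-1}$. For large $n$ the group $J_n=\langle J,h_n\rangle$ equals $J*\langle h_n\rangle$ and is convex cocompact of infinite index. Moreover $J_n\to J$, and with a fixed sign
\[ t^{-\psi(h_n)}\bigl(\lk_{J_n}(u,v)-\lk_J(u,v)\bigr)\longrightarrow\pm\alpha_{g_1}(u)\beta_{g_2}(v). \]
\end{lemma}

\begin{proof}
The points $g_1\gamma^+$ and $g_2\gamma^-$ lie in different $J$--orbits, since no element of $\Gamma$ reverses an axis. So for large $n$ the element $h_n$ attaches a $1$--handle along small discs around them. The broken geodesics given by reduced words $g=j_0h_n^{\pm1}j_1\cdots h_n^{\pm1}j_s$ are quasi-geodesics with constants independent of $n$. This proves the first assertions.

If $\langle u,gv\rangle\ne0$, this broken geodesic fellow-travels an upward flow segment. Hence all exponents are $+1$, and $\psi(j_i)\ge d(o,j_io)/C-C$ for a constant $C$. Fix $m$. For large $n$, the terms with $g\notin J$ and $\psi(g)\le\psi(h_n)+m$ therefore have $g=jh_nj'$, with $j,j'$ in a finite set independent of $n$. It remains to show that for fixed paths $e,e'$ and large $n$,
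\[ \langle e,\gamma^ne'\rangle=\pm(e\cdot W^s)(e'\cdot W^u). \]
We apply this to the paths in $g_1^{-1}j^{-1}u$ and $g_2^{-1}j'v$.

The left side is the intersection number of the projections to $\mc O$. Let $Q\subset\mc O$ be a compact disc containing the projections of $e$ and $e'$. As $n$ grows, $Q\cap\gamma^nQ$ accumulates only on $W^s$, and $Q\cap\gamma^{-n}Q$ only on $W^u$. So for large $n$ the number is unchanged by homotopies of $e,e'$ in $Q$ rel endpoints. Arrange that $e$ crosses $W^s$ in short unstable arcs and that $e'$ crosses $W^u$ in short stable arcs. For large $n$ each pair of such arcs gives exactly one crossing, and there are no others.
\end{proof}

\subsection{Choosing the cover}

\begin{lemma}\label{l:complete}
Let $Z$ be a block with connected boundary $Y$ and $\psi|_Y\ne0$. Let $\eta$ be dual to a class in $H_2(Z)$, and put $\theta=\psi-\eta$. Then $Z$ embeds in a connected finite cover $N$ so that $H_2^\theta(Z)\to H_2^\theta(N)$ is onto for every field $k$.
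\end{lemma}

\begin{proof}
In any finite cover $N=Z\cup_YE$ we have $\theta=\psi$ on $E$. Since $N$ fibers, $H_*^\pm(N)=0$. As $H_2^\pm(Y)=0$, the Mayer--Vietoris sequence gives
\begin{equation}\label{e:H2}
H_2^\pm(Z)=H_2^\pm(E)=0.
\end{equation}
Thus $\dim H_1^-(Z)=-\chi(Z)$. By duality, the kernel $\mc L$ of $H_1^+(Y)\to H_1^\theta(Z)$ is half-dimensional, so it too has dimension $-\chi(Z)$.

Let $J=\pi_1Z$. For $J'\ge J$ such that $Z$ embeds in $X_{J'}$, consider the pairing
\[ \lk_{J'}\colon\mc L\times H_1^-(Z)\to\K. \]
Suppose it is nonsingular for $J'=\pi_1N$. Then $\mc L$ injects into $H_1^+(E)$, and the conclusion for $k$ follows from Mayer--Vietoris and \eqref{e:H2}.

Suppose instead that $J'$ is convex cocompact of infinite index, with $J$ as a free factor, and that the pairing is singular. Choose nonzero $u$ and $v$ in its left and right kernels. If $u$ vanished in $H_1^+(Z)$, it would link neither push-off of any $-$--cycle on $Y$, and so would vanish in $H_1^+(Y)$. So $u\ne0$ in $H_1^+(Z)$. Since $J$ is a free factor, $u$ and $v$ remain nonzero in $H_1^\pm(X_{J'})$.

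Apply Lemmas \ref{l:detect} and \ref{l:perturb} to $J'$. The matrix of the pairing changes by $\pm t^{\psi(h_n)}(\alpha\otimes\beta+o(1))$, where $\alpha(u)\beta(v)\ne0$. Border a maximal nonsingular submatrix by $u$ and $v$. The resulting minor is $t^{\psi(h_n)}(a+o(1))$ with $a\ne0$, so the rank increases for large $n$. After finitely many steps the pairing is nonsingular.

Do this first for $k=\Q$, using bases defined over $\Z[t^{\pm1}]$. The determinant is a nonzero element of $\Z((t))$, so the pairing is also nonsingular over $\F_p$ for all but finitely many $p$. Treat the remaining primes in turn. At each step take $n$ so large that the determinants already obtained keep their lowest terms. Finally, separability gives finite-index subgroups converging to $J'$, and one of these works for all prime fields, hence for all fields.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:cyclic}]
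Add $1$--handles to $Z$ so that its boundary is connected and $\psi$ is nonzero on it. This does not change $H_2$. Close $\psi|_Z$ as in Section \ref{ss:double}, obtaining a block $Z^+$ and a dual class $\eta$. Then $\theta=\psi-\eta$ is $0$ on $Z$, is $2\psi$ on $Z'$, and is $\psi$ on $D$. We have $H_2^\theta(Z')=0$ by \eqref{e:H2}, with $t^2$ in place of $t$. We have $H_2^\theta(Z^+,Z\cup Z')=0$ by excision, because $\psi|_F\neq0$. So $H_2^\theta(Z)\to H_2^\theta(Z^+)$ is onto.

Let $N$ be given by Lemma \ref{l:complete} for $Z^+$. Then $H_2^\theta(Z^\circ)\to H_2^\theta(N)$ is onto for all $k$. This remains true when we divide $\theta$ to make it primitive.

Take a surface dual to $\theta$ in the complement of $Z^\circ$, compress it there, and discard spheres. Call the result $\Sigma$. It is incompressible in $N$, since $\partial Z^\circ$ is. Its components miss the quasi-Fuchsian surface $\partial Z^\circ$, so they are not virtual fibers and hence are walls.

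Let $N_\infty$ be the infinite cyclic cover, and let $h\in H_2(N_\infty;\F_p)$. For some nonzero Laurent polynomial $f$, the class $f(t)h$ is carried by lifts of $Z^\circ$. If a loop $\ell$ misses these lifts, then $f(t)\sum_j(h\cdot t^j\ell)t^j=0$. Therefore $h\cdot\ell=0$.

Let $W$ be the compact manifold obtained from $N$ by removing $Z^\circ$ and cutting along $\Sigma$. By the last paragraph and Lefschetz duality, every class in $H_2(W;\F_p)$ is carried by $\partial W$. Likewise every class in $H_2(W_L;\F_p)$ is carried by $\partial W_L$ and the lifts of $Z^\circ$ in $W_L$. In both (1) and (2), all such classes are therefore reductions of integral classes. As this holds for every $p$, the first homology is torsion-free.
\end{proof}

\section{Swaps and gates}\label{s:gates}

\subsection{Swaps}

The \emph{type} of a wall is its co-oriented immersion into $M$. A wall of a given type comes with a fixed identification with the domain of that immersion. To \emph{swap} two disjoint walls $S,S'$ of the same type, cut along both and glue the positive side of each to the negative side of the other. The result is again a cover of $M$ of the same degree.

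We also allow several parallel copies of one wall $S$ to be swapped with walls $S_1,\ldots,S_r$ of the type of $S$. The result is homeomorphic to the cover obtained by regluing $S,S_1,\ldots,S_r$ by a cyclic permutation.

Let $N'$ be obtained from a finite cover $N$ by swapping disjoint pairs $(S_i,S_i')$. Put $\Delta=\bigoplus_iH_1(S_i)$. For $z\in\Delta$ let $z'$ be the corresponding class on the $S_i'$, and use superscripts $\pm$ for push-offs. Define $\delta\colon\Delta\to H_1(N)$ by $\delta z=z-z'$. Put $\Delta_0=\delta^{-1}(T(N))$, and for $z,w\in\Delta_0$ let
\[ \Phi(z,w)=\lk(z^+-z'^{-},\,w-w')\in\Q \]
be the ordinary rational linking number. Let $\lambda$ be the $\Q/\Z$--valued linking form on $T(N)$, and let $\perp$ refer to $\lambda$.

\begin{lemma}\label{l:swap}
Suppose that every homomorphism $\Delta/\Delta_0\to\Z$ has the form $z\mapsto h\cdot\delta z$ for some $h\in H_2(N)$.
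\begin{enumerate}
\item If $\Phi=0$ then $T(N')\cong V^\perp/V$, where $V=\delta(\Delta_0)$.
\item If $T(N)=0$ and $\det\Phi\neq0$ then $T(N')\cong\coker\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be $N$ cut along all the surfaces, and write $\mu(z)=z^+-z^-\in H_1(W)$. Put
\[ G=H_1(W)/\langle\mu(z)+\mu(z')\rangle,\qquad l(z)=z^+-z'^{-}. \]
By Mayer--Vietoris, $G/\mu(\Delta)$ and $G/l(\Delta)$ embed with free cokernel in $H_1(N)$ and $H_1(N')$ respectively.

Let $G_0\le G$ be the preimage of $T(N)$. Then $l(\Delta)\cap G_0=l(\Delta_0)$. The hypothesis makes $\Delta/\Delta_0\to H_1(N)/T(N)$ split injective, so $G/(G_0+l(\Delta))$ is torsion-free. Hence $T(N')$ is the torsion subgroup of $G_0/l(\Delta_0)$.

The kernel of $\mu\colon\Delta\to G$ consists of the classes $(h\cap S_i-h\cap S_i')_i$ with $h\in H_2(N)$. The intersection form identifies $\Delta$ with its dual and takes such a class to $z\mapsto\pm h\cdot\delta z$. By hypothesis, $\mu(\Delta)\cong\Hom(\Delta_0,\Z)$. Now send an element of $G_0$ to its class in $T(N)$ together with its linking numbers with the cycles $w-w'$, for $w\in\Delta_0$. This gives
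\[ G_0\cong\{(\tau,\xi)\in T(N)\times\Hom(\Delta_0,\Q):\ \xi\equiv\lambda(\tau,\delta(\cdot))\bmod\Z\}, \]
with $l(z)=(\delta z,\Phi(z,\cdot))$. The torsion subgroup of $G_0$ is $V^\perp\times0$. Both assertions follow.
\end{proof}

\subsection{Gates}

\begin{definition}
A \emph{gate} is a clean block $Z$ with disjoint walls $S_a$ in its interior, called \emph{ports}, whose complement is connected. Its \emph{state lattice} is the kernel $K$ of $\bigoplus_aH_1(S_a)\to H_1(Z)$. We require that every homomorphism $\bigoplus_aH_1(S_a)/K\to\Z$ is given by intersection with a class in $H_2(Z)$.
\end{definition}

Fix one type $P$ and simple closed curves $x,y$ on it with $x\cdot y=1$. A \emph{terminal} is an ordered pair $(a,a')$ of ports of type $P$, and its class is $e=x_a-x_{a'}$. In all the gates below, the states restrict on each port to multiples of a single simple closed curve. So their linking numbers do not depend on the direction of push-off.

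\begin{lemma}\label{l:gates}
The following gates exist.
\begin{enumerate}
\item A \emph{copy gate}, with three terminals and $K=\langle e_1+e_2+e_3\rangle$.
\item An \emph{addition gate}, with three terminals and $K=\langle e_1+e_3,e_2+e_3\rangle$.
\item For any type $S$ and any simple closed curve $z$ on it, a \emph{reading gate}. It has one terminal and two further ports $b,b'$ of type $S$, and $K=\langle e+z_b-z_{b'}\rangle$.
\item A \emph{Hopf gate}, with two terminals and $K=\langle e_1,e_2\rangle$.
\end{enumerate}
The linking matrix on $K$ is zero in the first three cases and is $\pm\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ in the last.
\end{lemma}

\begin{proof}
A product neighborhood of a wall, in the cover corresponding to its group, is a block. Let $Z_0$ be obtained from several such products by adding $1$--handles to make the boundary connected. Recall that a basis of an isotropic direct summand of $H_1(\partial Z_0)$ is represented by disjoint simple closed curves.

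For (1), use three products of type $P$ and double along $x_1^++x_2^++x_3^+$. For (2), double instead along $x_1^++x_3^+$ and $x_2^++x_3^+$. For (3), use products of types $P$ and $S$ and double along $x^++z^+$. In each case the positive push-offs of the states bound in the complement of the ports. So the linking matrix is zero.

For (4), use two products $a,b$ of type $P$, and put
\[ c_1=x_a^++y_b^+-y_b^-,\qquad c_2=x_b^++y_a^+-y_a^-. \]
Then $c_1\cdot c_2=1-1=0$. Take two more copies $Z_0',Z_0''$ of $Z_0$. Use Lemma \ref{l:attach} to join $Z_0$ to $Z_0'$ along $c_1$ and to $Z_0''$ along $c_2$, and make the boundary connected. The terminals are $(a,a')$ and $(b,b'')$. In the complement of these four ports, $e_1^+$ is homologous to $y_b^--y_b^+$, and $e_2^+$ to $y_a^--y_a^+$. This gives the linking matrix.

In all four cases, the computation \eqref{e:double} shows that the block is clean, that $K$ is as stated, and that the homology of the ports spans a direct summand. Now apply Lemma \ref{l:close}.
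\end{proof}

\subsection{Programs}

Suppose that a finite cover $N$ contains a system $\mc S$ of disjoint walls, and a supply of gates disjoint from each other and from $\mc S$. A \emph{program} is an acyclic circuit with input $u\in\Z^\rho$, each step of which copies a value, adds two values or subtracts them. Its outputs are linear forms in $u$, and each is used in one of three ways.
\begin{itemize}
\item An output $f$ may be assigned two walls $S,S'\in\mc S$ of the same type and a simple closed curve $z$ on that type.
\item Two outputs $f,f'$ may be paired.
\item An output may be discarded.
\end{itemize}
Summing over the outputs of the first kind, and over the pairs, put
\[ v(u)=\sum f(u)(z_S-z_{S'}),\qquad
\Phi_1(u,u')=\sum\bigl(f(u)f'(u')+f'(u)f(u')\bigr). \]
Each term of $v(u)$ is placed on its own parallel copies of $S$ and $S'$, with the surface framing. We assume that every $v(u)$ is torsion in $H_1(N)$, and we let $\Phi_0$ be the linking matrix of these framed cycles.

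\begin{lemma}\label{l:program}
Every such program is realized by swaps which satisfy the hypothesis of Lemma \ref{l:swap}, with $\Delta_0=\Z^\rho$, $\delta|_{\Delta_0}=v$ and $\Phi=\Phi_0+\Phi_1$. At most one gate is used for each input, step and output. Each component of $N$ lies, after cutting, in a single component of $N'$.
\end{lemma}

\begin{proof}
Call the coefficient of $e$ in a state the \emph{value} at that terminal. To connect terminals $(a,a')$ and $(b,b')$, swap $a$ with $b'$ and $a'$ with $b$. For an element $z\in\Delta$ such that $z-z'$ restricts to a state in each gate, this makes the two values equal. Swapping $a$ with $b$ and $a'$ with $b'$ makes them opposite. Thus all signs are at our disposal.

Use copy and addition gates for the steps, and a Hopf gate for each pair of outputs. For each input and each discarded output, use one terminal of a Hopf gate and leave the other unused. Connect an output of the first kind to a reading gate, and swap the ports $b,b'$ of that gate with the parallel copies of $S',S$.

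Consider the map from $\Delta$ to the direct sum, over the gates, of the free groups $\bigoplus_aH_1(S_a)/K$. Over $\Z$, and over every $\F_p$, its kernel is freely parametrized by the $\rho$ inputs. So its cokernel is torsion-free. By the definition of a gate, every homomorphism $\Delta\to\Z$ vanishing on the kernel is therefore given by $2$--cycles in the gates. In particular $\Delta_0$ lies in the kernel. Conversely, $\delta$ equals $v$ on the kernel, so the kernel is $\Delta_0$. States bound inside their gates, so they link nothing outside them. This gives the formula for $\Phi$.

Finally, a path in $N$ crossing a port can be rerouted inside its gate. A path crossing a swapped copy of a wall of $\mc S$ can be rerouted through the reading gate.
\end{proof}

Fix a spin structure on $M$ and pull it back to all covers. A framed knot has a \emph{parity} in $\Z/2$, which is zero if it inherits the bounding spin structure. This depends only on the framed curve in $M$, and the parity of a link is the sum over its components. If a framed link $\ell$ with push-off $\ell'$ represents $\tau\in T(N)$, then
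\[ q(\tau)=\tfrac12\bigl(\lk(\ell,\ell')+\text{parity}(\ell)\bigr)\in\Q/\Z \]
depends only on $\tau$. This is the standard quadratic form with associated bilinear form $\lambda$; see \cite{Mass}. A \emph{metabolizer} is a subgroup $V\le T(N)$ with $q|_V=0$ and $V^\perp=V$.

\begin{corollary}\label{c:program}
\leavevmode
\begin{enumerate}
\item Suppose that $v(\Z^\rho)$ is a metabolizer and that the entries of $\Phi_0$ are at most $h$ in absolute value. With $O(\rho^2\log(2+h))$ further gates we obtain $T(N')=0$.
\item If $T(N)=0$ and $A$ is a finite abelian group, then with $O(\log|A|)$ gates we obtain $T(N')\cong A$.
\end{enumerate}
The implied constants are absolute, and these gates are copy, addition and Hopf gates.
\end{corollary}

\begin{proof}
An even symmetric integer matrix has the form $E+E^{\mathsf T}$. Pairing $u_i$ with $(Eu)_i$ realizes it as $\Phi_1$. If its entries are bounded by $h$, these outputs take $O(\rho^2\log(2+h))$ steps to compute, by binary expansion.

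In (1), the link $v(u)$ has parity zero, since its components come in pairs covering the same framed curve in $M$. As $q$ vanishes on $v(\Z^\rho)$, the matrix $\Phi_0$ is integral and even. Take $\Phi_1=-\Phi_0$ and apply Lemma \ref{l:swap}(1).

For (2), take $v=0$. The group $\Z/a$ is the cokernel of $(a)$ if $a$ is even. If $a$ is odd it is the cokernel of $\left(\begin{smallmatrix}2&1\\1&(1\pm a)/2\end{smallmatrix}\right)$, which is even for one choice of sign. Realize one such matrix for each cyclic factor of $A$, and apply Lemma \ref{l:swap}(2).
\end{proof}

\subsection{Balanced cycles}

From now on, each wall of $\mc S$ is assigned a type from a finite list, which may contain repetitions. Put $\mc C=\bigoplus_{S\in\mc S}H_1(S)$. Let $s\colon\mc C\to\bigoplus_{\text{types}}H_1$ add up the classes on the walls of each type. A cycle in $\mc C$ is \emph{balanced} if it lies in $\ker s$.

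Balanced cycles can be produced by programs. Fix a basis of simple closed curves for the homology of each type. If a basis curve $z$ has coefficients $d_1,\ldots,d_r$ on the walls of its type, with sum zero, then
\begin{equation}\label{e:partial}
\sum_jd_jz_j=\sum_{j<r}(d_1+\cdots+d_j)(z_j-z_{j+1}).
\end{equation}

Let $U\le T(N)$ consist of the torsion classes represented in $\mc C$, and let $U_0\le U$ consist of those represented by balanced cycles.

\begin{definition}
The system $\mc S$ is \emph{adequate} if $U^\perp\le U_0$ and $q$ vanishes on $U^\perp$.
\end{definition}

Let $W$ be $N$ cut along $\mc S$. Then $U$ is the kernel of $T(N)\to H_1(W,\partial W)$. The linking pairing between $T(W)$ and the torsion of $H_1(W,\partial W)$ is nonsingular, so
\begin{equation}\label{e:Uperp}
U^\perp=\operatorname{image}\bigl(T(W)\to T(N)\bigr).
\end{equation}
In particular, if $H_1(W)$ is torsion-free then $U=T(N)$ and $\mc S$ is adequate.

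\begin{lemma}\label{l:metab}
Suppose that $\mc S$ is adequate and that the positive integer $e$ annihilates $U/U_0$. Let $m=8e^2$. Then the disjoint union of $m$ copies of $N$ has a metabolizer all of whose elements are represented by balanced cycles.
\end{lemma}

\begin{proof}
Let $T=T(N)$. By the four squares theorem there is a $4\times4$ integer matrix $Q$ with $Q^{\mathsf T}Q=(2|T|-1)I$. Since $2|T|q=0$, the graph of $Q$ is a metabolizer of $T^8$. So $T^m$ has a metabolizer $V_0$.

Let $U'=\{(u_i)\in U^m:\sum u_i\in U_0\}$. Its elements have balanced representatives: represent each $u_i$ in $\mc C$, and correct the first representative by a null-homologous cycle. We have
\[ U'^\perp=(U^\perp)^m+\{(w,\ldots,w):w\in U_0^\perp\}. \]
The two summands are orthogonal because $U^\perp\le U_0$, and $q$ vanishes on the first. If $w\in U_0^\perp$ then $ew\in U^\perp$, so $mq(w)=8q(ew)=0$. Hence $q$ vanishes on $U'^\perp$, and in particular $U'^\perp\le U'$.

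Put $V=U'^\perp+(V_0\cap U')$. Then $V\le U'$ and $q|_V=0$. By the modular law, $V^\perp=U'\cap(V_0+U'^\perp)=V$.
\end{proof}

\section{Walls of finitely many types}\label{s:types}

\begin{proposition}\label{p:types}
There is a finite list of types $\mc T$, depending only on $M$, so that every clean block embeds in a finite cover of $M$ disjointly from an adequate system of walls with types in $\mc T$.
\end{proposition}

Let $Z\subset X_J$ be a clean block. We enlarge it in two stages, to $Z_1$ and then $Z_2$, so that its boundary breaks up into surfaces from a finite list. In this section all bounds and finite lists are independent of $Z$.

\subsection{The manifold $Z_1$}

Let $Y=\partial\X_J$. Give the mirror image $\check Z$ of $\X_J$ a Riemannian metric which induces the conformal structure of $Y$ on its boundary. A compact Riemannian $3$--manifold with boundary has, for arbitrarily small $\epsilon$, a smooth triangulation whose simplices are bilipschitz to regular simplices of side $\epsilon$, with a universal constant. (This goes back to Whitney \cite{Whitney}; see \cite{Bowditch} for this form, including boundary.) Choose such a triangulation of $\check Z$. Its valence is bounded, and by subdividing regularly we may take its edges as nearly straight as we like.

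Write the ordinary double of $Z$ as $\X_J\cup(Y\times[0,1])\cup\check Z$, and divide $Y\times[0,1]$ into triangular prisms. Let $Z_1$ be the union of $\X_J$ with a regular neighborhood of the edges not in $Y$. The $2$--cells not in $Y$ meet $\partial Z_1$ in disjoint curves, which we orient and call \emph{cuffs}.

The cuffs cut $\partial Z_1$ into four-holed spheres, one in each $3$--cell. The two sides of a cuff lie in different four-holed spheres. Each of these is $\pi_1$--injective in $Z_1$, as one sees by collapsing $\X_J$ to a point. Let $B\le H_1(Z_1)$ be spanned by the cuffs. Then $H_1(Z_1)/B$ is the first homology of the double, which is $H_1(Z)\oplus H_1(Z,\partial Z)$. Thus
\begin{equation}\label{e:B}
H_1(Z_1)/B\ \text{ is torsion-free.}
\end{equation}

We now realize $Z_1$ as a Kleinian manifold, in a uniform way. For each vertex of $\check Z$ take a copy of $\HH^3\cup S^2$, with $S^2$ triangulated as the link of that vertex. There are finitely many links, and we fix a model for each. For a vertex of $Y$, develop its star into $S^2$. For small $\epsilon$ the developing map is nearly a similarity. Since $\Gamma$ is cocompact, we can apply an element of $\Gamma$ so that the star has unit size up to a bounded bilipschitz factor. The transitions between these charts at adjacent vertices then lie in a finite subset of $\Gamma$.

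In these charts, every vertex $a$ of $Y$ or of a link is the center of a round disc $B_a$ of a fixed small radius, and these discs are disjoint. By compactness there is a finite subset of $\Gamma$ which contains, for any two such discs, an element mapping the exterior of $\frac12B_a$ into $\frac12B_b$. Use these elements to attach the $1$--handles of $Z_1$, and continue the edges through each handle with bounded twisting.

A neighborhood of any four-holed sphere is now covered by boundedly many uniformly bilipschitz charts, with transitions in a finite subset of $\Gamma$. So, after conjugation, the cuffs represent elements $c$ from a finite set. They have disjoint collars which develop to a precompact family of embedded annuli in the tori $\partial\X_{\langle c\rangle}$. By compactness, there is a finite list of labels $(c,\mc A)$ such that each collar contains a copy of one of the annuli $\mc A$. Assign such a label to each cuff.

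Each disc $B_a$ contains limit points of $\pi_1Z_1$. So for small $\epsilon$ the limit set is nearly dense in the visual sphere of every point of $Z$, and $Z$ lies in the interior of the convex core of $Z_1$. We always take $\epsilon$ this small.

\subsection{Refining the labels}

An integer combination of cuffs has a \emph{label sum} in the free abelian group on the list of labels. Let $\mc R$ be the subgroup generated by the label sums of all null-homologous combinations, in all the manifolds $Z_1$ obtained as above from all clean blocks. Write the quotient as
\[ \mathfrak C=\Z^a\oplus\Z/e_1\oplus\cdots\oplus\Z/e_b. \]
For each $Z_1$, the label sum defines a homomorphism $B\to\mathfrak C$.

\begin{lemma}\label{l:lift}
For $\epsilon$ small enough, this homomorphism lifts to $\beta\colon B\to\Z^{a+b}$ with bounded values on the cuffs.
\end{lemma}

\begin{proof}
The first $a$ coordinates are determined by the labels. By \eqref{e:B}, a coordinate $B\to\Z/e$ extends to a class in $H^1(Z_1;\Z/e)$. Since $H_1(Z)$ is torsion-free, each of the finitely many classes in $H^1(Z;\Z/e)$ has an integral lift. Represent these lifts by maps from $\X_J$ to the circle. For small $\epsilon$ they give cocycles with values in $\{0,\pm1\}$ on the edges of $Y$. Extend the appropriate one over the remaining edges, with values in $[0,e)$, so as to lift the given class. A cuff runs along at most four edges.
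\end{proof}

The group $\mc R$ is generated by label sums coming from finitely many $Z_1$. Enlarge the bound in Lemma \ref{l:lift} so that it holds for these too. From now on we use only those $Z_1$ for which it holds. The \emph{refined label} of a cuff is its label together with the value of $\beta$ on it. There are finitely many refined labels.

\subsection{The block $Z_2$}

Each four-holed sphere has a vector which counts its boundary cuffs by refined label, with a sign according to whether it lies on the left or the right of the cuff. These vectors come from a finite set and sum to zero. By Gordan's lemma, the monoid of nonnegative integer relations among a finite set of vectors is finitely generated. So we can partition the four-holed spheres into groups of bounded size, each with sum zero. Hence there is a permutation $\pi$ of the cuffs, preserving refined labels, such that the left side of each cuff $c$ and the right side of $\pi(c)$ lie in the same group.

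Write $\pi=\pi_2\pi_1$, where $\pi_1^2=\pi_2^2=1$ and both factors preserve each cycle of $\pi$. In each annulus $\mc A$ on our list, fix three disjoint parallel annuli $\mc A^0,\mc A^1,\mc A^2$, in order from left to right. For $i=1,2$ and each orbit of $\pi_i$, apply the uniform case of Lemma \ref{l:attach} to the corresponding one or two copies of $\mc A^i$.

Let $Z_2$ be the $1$--neighborhood of the convex core of the result. It is a connected block containing $Z$. We identify $\partial Z_2$ with the conformal boundary by the nearest point retraction, and regard each cuff as the core of its copy of $\mc A^0$.

\begin{lemma}\label{l:Z2}
\leavevmode
\begin{enumerate}
\item The components of $\partial Z_2$, co-oriented outwards, are walls. Their types, together with the labeled copies of the annuli $\mc A^0$ on them, come from a finite list $\mc T_0$.
\item Every element of $T(Z_2)$ is a combination of cuffs with label sum in $\mc R$.
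\end{enumerate}
\end{lemma}

\begin{proof}
The gluing annuli cut $Z_2$ into $Z_1$ and products $D\times[0,1]$. They cut $\partial Z_2$ into four-holed spheres, annuli, copies of the surfaces $F$, and closed surfaces $D\times\{0\}$. Each of these is $\pi_1$--injective in its piece, and no essential arc in one of them is homotopic in that piece, rel endpoints, into a gluing annulus. By the normal form for graphs of groups, $\partial Z_2$ is incompressible. So its components are quasi-Fuchsian.

On $\partial Z_2$, the left side of a cuff $c$ is joined to the right side of $\pi(c)$ through two surfaces $F$. So a component of $\partial Z_2$ is either one of finitely many surfaces $D\times\{0\}$, or is made of boundedly many four-holed spheres and surfaces $F$. In both cases it is covered by boundedly many charts with transitions in a finite subset of $\Gamma$. Up to conjugacy there are therefore finitely many possibilities for its group, its component of the domain of discontinuity, and the labeled annuli on it. That component of the domain determines the corresponding boundary component of the $1$--neighborhood of the convex hull. This proves (1).

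The group $H_1(Z_2)$ is the direct sum of a free group and $H_1(Z_1)/\langle c-\pi_i(c)\rangle$. By \eqref{e:B} its torsion lies in the image of $B$. The map $\beta$ descends to that image, and it vanishes on torsion. Hence so does the map to $\mathfrak C$. This proves (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:types}]
We first build a block which compares cuffs. Take two annuli with the same label on members of $\mc T_0$. Take a product block of each of the two types, and join them along these annuli by Lemma \ref{l:attach}. The result contains walls of the two types on which the two cuffs are homologous. Its first homology is torsion-free, since a simple closed curve is primitive or zero in the homology of its surface. Do this for every such pair, and join the results by $1$--handles to get a clean block $Z_*$.

Let $\nu(Z_2)\in\Z^{\mc T_0}$ count the boundary components of $Z_2$ by type. Choose finitely many blocks $Z^{(1)},\ldots,Z^{(n)}$ of the form $Z_2$ so that:
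\begin{enumerate}
\item[(i)] the vectors $\nu(Z^{(i)})$ generate the subgroup spanned by all the $\nu(Z_2)$;
\item[(ii)] the label sums of null-homologous combinations of cuffs in the $Z^{(i)}$ generate a group containing $\mc R$; and
\item[(iii)] $Z^{(1)}$ is built from $Z_*$.
\end{enumerate}
Apply Proposition \ref{p:cyclic} to each $Z^{(i)}$, which has incompressible boundary. We get an exterior $E_i$ with $\partial E_i=\partial Z^{(i)}$, and a union of walls $\Sigma_i\subset E_i$ with $H_1(E_i\setminus\Sigma_i)$ torsion-free. Let $\mc T$ consist of $\mc T_0$ and the types of the components of the $\Sigma_i$.

Now let $Z$ be any clean block, and form $Z_2$. By (i) there are positive integers $a_i,b_i$ with
\[ \nu(Z_2)+\sum a_i\nu(Z^{(i)})=\sum b_i\nu(Z^{(i)}). \]
Glue $Z_2$ and $a_i$ copies of each $Z^{(i)}$ to $b_i$ copies of each $E_i$, matching boundary components of the same type. The result is a finite cover $N$ of $M$. Let $\mc S$ consist of the gluing surfaces, the copies of the $\Sigma_i$, and the walls in one copy of $Z_*$. These all miss $Z$.

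Apply \eqref{e:Uperp} to $\mc S$ without the walls in $Z_*$; adding those walls only shrinks $U^\perp$. We see that $U^\perp$ lies in the span of the images of $T(Z_2)$ and of the copies of the $T(Z^{(i)})$. Classes from different pieces have linking number zero. So it suffices to show that each class $d$ from one of these groups lies in $U_0$ and has $q(d)=0$.

By Lemma \ref{l:Z2}, $d$ is a combination of cuffs with label sum in $\mc R$. By (ii) we can subtract null-homologous cycles to make its label sum zero. Its image under $s$ is then a sum of differences of cuffs with equal labels. Subtracting null-homologous cycles in $Z_*$ makes it balanced. So $d\in U_0$.

Finally, consider any combination of cuffs which is torsion in one of the blocks. Represent it by parallel curves on the boundary, with the surface framing. Its self-linking number is zero, because the push-off can be moved out of the block. So $q$ of its class is half its parity, and the parity is a linear function of the label sum. Applying this to the null-homologous combinations in (ii) shows that the parity vanishes on $\mc R$. Hence $q(d)=0$.
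\end{proof}

\section{The proof of Theorem \ref{t:main}}\label{s:proof}

We make the following choices, in order.

Let $\mc T$ be the list from Proposition \ref{p:types}. Take a copy gate, an addition gate, a Hopf gate, and a reading gate for each basis curve of each type in $\mc T$. Join them by $1$--handles to form a clean block, the \emph{board}. Apply Proposition \ref{p:cyclic} to the board, obtaining $N$, $\theta$ and $\Sigma$.

Next take a reading gate for each basis curve of each component of $\Sigma$, and join these to form a clean block. By Proposition \ref{p:types} it lies in a finite cover $N^*$, disjointly from an adequate system with types in $\mc T$. By Lemma \ref{l:metab}, some number $m^*$ of copies of $N^*$ has a metabolizer represented by balanced cycles. Fix a program for it as in Corollary \ref{c:program}(1). This program uses only gates of the kinds found on the board.

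Let $L$ be a constant to be chosen, and let $r\to\infty$. Let $N_{Lr}$ be the cyclic cover of $N$ of degree $Lr$ dual to $\theta$. As its system of walls take every $L$th lift of $\Sigma$, with the components of $\Sigma$ as the list of types. These walls cut it into $r$ copies of $W_L$. There is a constant $C_0$, independent of $L$ and $r$, so that at least $(L-C_0)r$ lifts of the board miss the walls.

\begin{lemma}\label{l:digits}
There are $m$ and $\rho$, independent of $r$, so that the disjoint union of $m$ copies of $N_{Lr}$ has a metabolizer generated by balanced cycles $v_1,\ldots,v_\rho$ as follows. Their coefficients are $O_L(1)$, except on two lifts of $\Sigma$, where they are $O_L(r)$. Each bounds a rational simplicial chain of $\ell^1$--norm $O_L(r)$, in a triangulation lifted from $N$.
\end{lemma}

\begin{proof}
Since $H_1(W_L)$ is torsion-free, $U=T(N_{Lr})$ and the system is adequate. A null-homologous cycle on the walls is a sum of cycles each of which bounds in one copy of $W_L$. So the image of such cycles under $s$ is a subgroup $I\le H_1(\Sigma)$ independent of $r$, and it is attained in a single copy of $W_L$. The group $U/U_0$ embeds in the torsion of $H_1(\Sigma)/I$. Hence Lemma \ref{l:metab} applies with $m$ independent of $r$.

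Since $H_1(W_{Lr})$ is also torsion-free, $T(N_{Lr})$ is carried by a single lift of $\Sigma$. So the metabolizer is generated by $\rho=m\,b_1(\Sigma)$ elements.

It remains to choose representatives. Up to a free summand, $H_1(N_{Lr})$ is the cokernel of the Mayer--Vietoris map
\[ \iota\colon H_1(\Sigma)^r\to H_1(W_L)^r. \]
Any torsion class is represented by an integral vector $\iota(\xi)$, where $\xi$ is rational with coordinates in $[0,1)$. The component of $\iota(\xi)$ in each $H_1(W_L)$ is bounded, and lies in the rational span of the boundary classes. Since $H_1(W_L,\partial W_L)$ is torsion-free, that component is the image of a bounded integral class on $\partial W_L$. So the torsion class is represented by a cycle on the walls with coefficients $O_L(1)$. This cycle bounds a rational chain of norm $O_L(1)$ in each piece.

Represent each generator of the metabolizer in this way. It also has a balanced representative, so its image under $s$ lies in $I$. That image has size $O_L(r)$. Subtracting a cycle of size $O_L(r)$ which bounds in one fixed copy of $W_L$ makes it balanced.
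\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Take the disjoint union of $m$ copies of $N_{Lr}$ and $\lceil mr/m^*\rceil$ groups of $m^*$ copies of $N^*$. This is a cover of $M$ of degree $O_L(r)$. The direct sum of the metabolizers above is a metabolizer for it. We count the gates needed to apply Corollary \ref{c:program}(1) to all the summands at once.

Put $v(u)=\sum u_iv_i$. The coefficient of a basis curve on a wall is a linear form in $u$. On all but two lifts of $\Sigma$, this form belongs to a finite set independent of $r$. As in the theory of addition chains \cite{Pip}, we compute each form in this set just once, with $O_L(1)$ gates in total, and then copy it as often as needed. The exceptional forms cost $O_L(\log r)$ gates.

Making the copies and forming the partial sums in \eqref{e:partial} takes an absolutely bounded number of gates for each basis curve on each wall. We also need fewer than $mr$ reading gates for each basis curve, and the copies of $N^*$ supply these. By Lemma \ref{l:digits}, the linking matrix $\Phi_0$ of the resulting cycles has entries bounded by a polynomial in $r$. Cancelling it costs $O_L(\log r)$ gates. Finally, each group of copies of $N^*$ needs its own copy of the fixed program.

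Altogether we need at most
\[ C_1mr+O_L(\log r) \]
gates from the boards, where $C_1$ depends on $\Sigma$ and $N^*$ but not on $L$. At least $(L-C_0)mr$ boards are available. Fix $L\ge C_0+C_1+2$. For all large $r$ there are enough boards, and some copy of $N_{Lr}$ has at least $r$ left unused.

By Lemmas \ref{l:program} and \ref{l:swap}(1), the swaps produce a cover with torsion-free first homology. By the last assertion of Lemma \ref{l:program}, one component of it contains $r$ disjoint unused boards. This component has degree $O(r)$.

Given $A$, take $r$ to be a sufficiently large constant multiple of $\log(2|A|)$, rounded up. Corollary \ref{c:program}(2), applied to this component, gives a connected cover $M'$ of the same degree with $T(M')\cong A$.
\end{proof}

\end{document}
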